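# Finite-time blow-up for Euler–Korteweg fluids and defocusing quasilinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, unforced, irrotational solutions of the Euler–Korteweg system on $\mathbb T^2\times\mathbb R$ that blow up in finite time. The energy is arbitrarily small, and the density stays arbitrarily close to a positive constant. The result holds for every pressure law and every capillarity law other than the quantum one. It also gives blow-up for the defocusing quasilinear Schrödinger equation, with any nontrivial quasilinear term. The mechanism is an infinite cascade of three-wave resonances.

## 1. Introduction

Let $\mathbb M=\mathbb T^2\times\mathbb R$, with coordinates $x=(x',y)$. Potential flows of a capillary fluid satisfy

$$\partial_t\rho+\operatorname{div}(\rho\nabla\theta)=0,\qquad \partial_t\theta+\tfrac12|\nabla\theta|^2+F(\rho)=K(\rho)\Delta\rho+\tfrac12K'(\rho)|\nabla\rho|^2. \tag{EK}$$

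The capillarity $K>0$ and the enthalpy $F$ are smooth. For $K=1/\rho+2h'(\rho)^2$ and $F=2\rho$, the Madelung transform $u=\sqrt\rho\,e^{i\theta/2}$ turns (EK) into

$$i\partial_tu+\Delta u+\Delta\big(h(|u|^2)\big)h'(|u|^2)u-|u|^2u=0. \tag{NLS}$$

Fix $\rho_*>0$. After adding a multiple of $t$ to $\theta$, we may assume $F(\rho_*)=0$.

**Theorem.** *Assume $(\rho K)'(\rho_*)\ne0$. Let $1<s_0<2$ and $\delta>0$. There are $T<\infty$ and a solution of (EK) with $(\rho-\rho_*,\theta)\in C^\infty([0,T);H^\infty(\mathbb M))$ such that:*

1. *$\sup_{t<T}\|(\rho-\rho_*,\theta)(t)\|_{H^s\cap C^s}$ is finite for every $0<s<2$, and is less than $\delta$ for $s=s_0$.*
2. *For both $\phi=\rho$ and $\phi=\theta$, and all $t$ close to $T$,*

$$\|\nabla^2\phi(t)\|_{L^\infty}\ge\frac{c}{T-t},\qquad \|\nabla^2\phi(t)\|_{L^2}\ge\frac{c}{(T-t)\,|\log(T-t)|}.$$

The hypothesis holds at some density unless $K=c/\rho$. That is the quantum case, where (EK) comes from a semilinear Schrödinger equation. For (NLS) we have $\rho K=1+2\rho h'^2$, which is constant only if $h$ is. This gives the following.

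**Corollary.** *Let $h$ be smooth and nonconstant on $[0,\infty)$. For some $\rho_*>0$, (NLS) has a smooth solution with $u(t)\in\sqrt{\rho_*}\,e^{-i\rho_*t}+H^\infty(\mathbb M)$ such that $\|\nabla^2u(t)\|_{L^2}\to\infty$ in finite time, while $|u|^2$ stays as close to $\rho_*$ as we please. If $h$ is not constant near $0$, then $\rho_*$ can be taken arbitrarily small.*

### Previous results

- **Finite growth.** Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT] obtained arbitrarily large finite growth of Sobolev norms for cubic NLS on $\mathbb T^2$. Giuliani and Scandone [GS] did so for quantum fluids near constant density. Cacchiò, Giuliani, Iandoli and Scandone [CGIS], the starting point of this paper, treated (NLS) on $\mathbb T^2$ for $s\ge7$ and $h(\rho)=O(\rho^2)$. They leave open the case $h'(0)\neq0$ and the existence of energy cascades for (EK).
- **Unbounded growth.** Chen [Ch] constructed global solutions of the semilinear cubic equation on $\mathbb T^2$ whose Sobolev norms diverge as $t\to\infty$.
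- **Existence.** (EK) is locally well posed [BDD, BMM]. Near a stable constant state on $\mathbb R^d$, $d\ge3$, small localized irrotational data give global solutions [AH].
- **Breakdown.** The mechanisms known to me are vacuum formation [A], virial arguments for focusing nonlinearities [CJS], and implosion or supercritical concentration, where the amplitude diverges [MRRS, X1, X2].

To my knowledge, the Theorem gives the first singularity for (EK) near a constant state, and the first infinite cascade for either equation outside the semilinear case. It does not settle blow-up on $\mathbb T^2$ or $\mathbb T^3$, and the data are not claimed to be small in $H^2$.

### The idea

When $(\rho K)'\neq0$, waves with wave vectors $\xi$ and $\xi^\perp$ resonantly generate a wave at $\xi+\xi^\perp$. Each such step speeds up the dynamics. There are two obstacles: unwanted resonances, and the waves left behind, which would destroy later resonances.

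We remove the unwanted resonances by slightly shifting each wave vector. Pairs of much longer *control waves* then move amplitude between the shifted modes. They also carry the newest waves in the $y$ direction into undisturbed fluid. The control waves are part of the smooth initial datum.

Several ideas are borrowed:

- Generations of frequencies come from [CKSTT], and trees of right triangles appear in [Ch].
- The accelerating, self-reproducing cascade is inspired by [KP, T, CM].
- The controls are the Raman transitions of optics.
- The expansion is nonlinear geometric optics in the spirit of [JMR].
- Solving backward from the singular time goes back to Merle [M].

## 2. Reduction and energy estimates

Following [BDD], put $l=\int_{\rho_*}^\rho\sqrt{K/\rho}\,d\rho$ and $a=\sqrt{\rho K}$. Then $w=\theta-il$ satisfies $w_t=ia\Delta w-\frac12\nabla w\cdot\nabla w-F$. By hypothesis, $da/dl\ne0$ at $l=0$. Multiplying $t$ by a positive constant and $w$ by a real constant, we obtain

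$$\mathcal E(w):=w_t-iA(\operatorname{Im}w)\Delta w+B\,\nabla w\cdot\nabla w+G(\operatorname{Im}w)=0. \tag{1}$$

Here $A$ and $G$ are real, $B$ is a real constant, $G(0)=0$, and $A(\eta)=1+2\eta+O(\eta^2)$. Thus $iA\Delta w=i\Delta w+(w-\bar w)\Delta w+\dots$

Write $\mathcal N(w)=1+\|\nabla^2w\|_\infty$.

**Lemma 1.** *Let $w,\tilde w$ take values in $H^\infty$ and be small in $W^{1,\infty}$, with $\mathcal E(w)=0$. For $t,t'$ in a time interval $I$,*

$$\|w(t)\|_{H^{2k}}\le C_k e^{C_k\int_I\mathcal N(w)}\|w(t')\|_{H^{2k}},$$

$$\|(w-\tilde w)(t)\|_2\le Ce^{C\int_I(\mathcal N(w)+\mathcal N(\tilde w))}\Big(\|(w-\tilde w)(t')\|_2+\int_I\|\mathcal E(\tilde w)\|_2\Big).$$

*Proof.* Suppose $v_t=iA\Delta v+(2ik\nabla A-2B\nabla w)\cdot\nabla v+R$. Choose a weight $m=m(\operatorname{Im}w)>0$ with $(mA)'=m(2kA'-2B)$. On integrating by parts, the terms containing $\operatorname{Im}(\bar v\nabla v)$ cancel, and

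$$\frac d{dt}\int m|v|^2=\int\big(m_t+2B\operatorname{div}(m\nabla\operatorname{Re}w)\big)|v|^2+2\operatorname{Re}\int m\bar vR.$$

The coefficient of $|v|^2$ is $O(\mathcal N(w))$.

For $v=\Delta^kw$, the Moser and Gagliardo–Nirenberg inequalities give $\|R\|_2\le C_k\mathcal N(w)\|w\|_{H^{2k}}$.

For $v=w-\tilde w$, take $k=0$. Then $|R|\le C\mathcal N(\tilde w)|v|+C|\nabla v|^2+|\mathcal E(\tilde w)|$, and $\|\nabla v\|_4^2\le C\|v\|_2\|\nabla^2v\|_\infty$. Gronwall's inequality gives both claims. ∎

Adding $\epsilon\Delta^2w$ to (1) preserves the first estimate locally in time for $k\ge3$. As in [BDD], this gives local existence in $H^\infty$ in both time directions. By Lemma 1 the solution is unique, and it continues as long as $\|w\|_{W^{1,\infty}}$ stays small and $\int\mathcal N(w)$ stays finite.

## 3. Frequencies

### 3.1 Scales

The singularity will occur at $t=0$, $y=0$. Stage $j$ runs during $-2\tau_j\le t\le-\tau_j$, near $y=y_j$, where

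$$\tau_j=2^{-j},\qquad \ell_j=j^{-2},\qquad v_j=\ell_j/\tau_j,\qquad y_j=-100\sum_{i\ge j}\ell_i .$$

Large constants $P,V,n_*$ are fixed, in this order, in §5. We require $n_*\in8\mathbb N$, $n_*\ge80$ and $n_*(2-s_0)\ge8$.

Fix a nondecreasing *ceiling* $\bar n_j\ge n_*$, tending to infinity so slowly that

$$\exp(C^{\bar n_{2j}})=o(\sqrt{\log j})\quad\text{for every }C. \tag{2}$$

A sequence $(n_j)$ is *admissible* if $n_1=n_*$, $n_{j+1}-n_j\in\{0,8\}$ and $n_j\le\bar n_j$. For $j\ge2$ put

$$N_j=2^{(n_1+\dots+n_{j-1})/2}\ge\tau_j^{-20},\qquad \varepsilon_j=\tau_j^{-3/2}N_j^{-2}.$$

**Until §7.3, all constants and all thresholds on $j$ are independent of the admissible sequence.** This lets us choose the sequence last.

A quantity is *moderate* if it is $O(j^C)$. By (2), $\exp(C^{n_j})$ and $N_{j+L}/N_j$ are moderate for fixed $C$ and $L$.

### 3.2 Modes and edges

Identify the horizontal plane with $\mathbb C$. A *main mode* $\alpha$ has a wave vector $\xi_\alpha=k_\alpha+\lambda_\alpha\in\mathbb C\times\mathbb R$. Its *carrier* $k_\alpha$ is a positive integer multiple of some $d\in\{\pm1,\pm i,\pm1\pm i\}$. Its *label* $\lambda_\alpha$ is orthogonal to $k_\alpha$.

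Main modes come in three kinds of *families*. Each family has its own variables $q$ and, where present, $\kappa$.

- A single resting mode has $\lambda=(idq,0)$.
- A single moving mode has $\lambda=(idq,\kappa)$.
- A triad consists of three resting modes with horizontal wave vectors $\xi,i\xi,(1+i)\xi$, where $\xi=k+idq$. Their carriers are $k,ik,(1+i)k$. We call the first two the inputs and the third the output.

An *edge* $e=(\alpha,\beta)$ joins modes of different families that have the same carrier $k$, with $\alpha$ resting. It carries a vector $\Pi_e$ orthogonal to both $k$ and $\lambda_\beta-\lambda_\alpha$, which depends on one new variable $p_e$:

- If $\beta$ rests, then $\Pi_e=(0,p_e)$.
- If $\beta$ moves, then $\alpha$ will be a single mode, and $\Pi_e=\big(idp_e,\,-|d|^2p_e(q_\beta-q_\alpha)/\kappa_\beta\big)$.

The edge has two *controls* $a$ and $b$. They have carrier zero and wave vectors

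$$\xi_a=\lambda_\beta-\Pi_e,\qquad \xi_b=\lambda_\alpha-\Pi_e.$$

Give each main mode and each control the time frequency $\omega=|\xi|^2$. Identify it with the pair $(\xi,\omega)$, regarded as a function of the variables. Then $\alpha+a=\beta+b$ on every edge, and the output of a triad is the sum of its inputs.

A *word* $\gamma$ is an integer combination of main modes and controls. The quantities $\xi_\gamma,k_\gamma,\lambda_\gamma,\omega_\gamma$ extend additively, and $\kappa_\gamma$ denotes the vertical component of $\xi_\gamma$. Put

$$D_\gamma=|\xi_\gamma|^2-\omega_\gamma.$$

We call $\gamma$ *resonant* if $D_\gamma$ vanishes identically in the variables.

**The modes of stage $j$.** The stage receives four resting modes from stage $j-1$, with carriers $i^lN_j$, $l\in\mathbb Z/4$. It contains the following.

1. For each generation $0\le m<n_j$, there are four triads, with $k=i^l(1+i)^mN_j$. Each triad input is joined by an edge to the output of generation $m-1$ that has the same carrier. For $m=0$ it is joined to the corresponding received mode.
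2. For each of the four final carriers $i^lN_{j+1}$, there are single resting modes $S,T_\nu,T'_\nu,O$ and moving modes $Z_\nu$, for $0\le\nu\le P$. The edges join

$$\text{last output}-S,\qquad S-T_\nu-Z_\nu-T'_\nu-O.$$

The four modes $O$ are passed on to stage $j+1$.

**Lemma 2.** *Every resonant word $\gamma$ is one of the following: zero; a main mode; or a word of* control type, *meaning that $k_\gamma=0$ and $\kappa_\gamma\in\{\kappa_a,\kappa_b\}$ for an edge whose variable occurs in $\gamma$. Moreover:*

*(a) If $\alpha$ is a main mode and $c$ is of control type, then $\alpha\pm c$ is nonresonant. So is $a+b$, for any edge.*

*(b) The only relations $\alpha+\alpha'=\beta$ among main modes are the triad relations.*

*(c) A relation $\beta=\alpha\pm c\pm c'$ between main modes $\alpha,\beta$ and controls $c,c'$ is either $\alpha=\alpha+c-c$ or an edge relation.*

*Proof.* In the plane $k^\perp$, write $\lambda_\beta-\lambda_\alpha=(h_e,\kappa_\beta)$. Here $h_e$ is a nonzero linear form in the $q$'s. Put $\mu_e=(-\kappa_\beta,h_e)$. Then $\Pi_e=s_e\mu_e$, and we may use $s_e$ as a variable in place of $p_e$.

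Since $a=b+\beta-\alpha$, every word can be written $\gamma=\gamma_0+\sum m_eb_e$, where $\gamma_0$ involves only main modes. The integers $m_e$ are determined by $\xi_\gamma$.

Suppose $D_\gamma\equiv0$. Its parts of degree $0$, $1$ and $2$ in $(q,\kappa)$ vanish separately. The part of degree $1$ is $2k_\gamma\cdot\lambda_\gamma$.

The coefficient of $s_e^2$ is $(m_e^2-m_e)|\mu_e|^2$. The coefficient of $s_es_{e'}$ is $2m_em_{e'}\mu_e\cdot\mu_{e'}$, and $\mu_e\cdot\mu_{e'}\not\equiv0$. So at most one $m_e$ is nonzero, and it then equals $1$.

*Case 1: all $m_e=0$.* The coefficient of $q_f^2$ shows that the contribution of the family $f$ is zero or one of its modes. For a triad, the condition reads $m_1^2+m_2^2=m_1+m_2$, where $m_1,m_2$ count the inputs.

The coefficients of $q_fq_{f'}$ show that the contributing modes have pairwise orthogonal carriers. The degree $1$ part shows that the sum of these carriers is parallel to each of them. Hence at most one family contributes.

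*Case 2: $\gamma=b+\gamma_0$, where $b$ belongs to $e=(\alpha,\beta)$.* Put $\gamma'=\alpha+\gamma_0$. At $s_e=0$, the degree $2$ parts of $D_\gamma$ and $D_{\gamma'}$ agree. As in Case 1, $\gamma'$ is a sum of modes from distinct families with pairwise orthogonal carriers.

The degree $0$ part now gives $|k_\gamma|^2=|k_\gamma+k_\alpha|^2-|k_\alpha|^2$, so $k_\gamma\perp k_\alpha$. If $k_\gamma\ne0$, the degree $1$ part makes every carrier in $\gamma'$ parallel to $k_\gamma$. Then $k_\alpha=k_{\gamma'}-k_\gamma$ is also parallel to $k_\gamma$, which is a contradiction. So $k_\gamma=0$.

Finally, the coefficient of $s_e$ gives $\mu_e\cdot(\lambda_{\gamma'}-\lambda_\alpha)=0$. Thus $h_e\kappa_{\gamma'}$ is a polynomial multiple of $\kappa_\beta$, which forces $\kappa_{\gamma'}\in\{0,\kappa_\beta\}$. Therefore $\kappa_\gamma=\kappa_b+\kappa_{\gamma'}\in\{\kappa_b,\kappa_a\}$.

Statements (a) and (b) follow from this classification. In (c), the integers $m_e$ force $c$ and $c'$ to belong to one edge and to have opposite signs. If $c\ne c'$, the coefficients of the $q$'s identify $\alpha$ and $\beta$ as the ends of that edge. ∎

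### 3.3 Choosing the variables

The variables of stage $j$ have the following target values:

- $q=v_j$ for resting families;
- $q=2v_j$ and $\kappa=Vv_j/2$ for moving modes;
- $p_e$ such that $\Pi_e$ has vertical component $2Vv_j$.

Each variable will be an integer within relative distance $j^{-2}$ of its target, so all horizontal wave vectors lie in $\mathbb Z^2$. In units of $v_j$, and up to $O(j^{-2})$, the vertical group velocity $2\kappa$ is:

- $V$ for a moving mode;
- $-3V$ and $-4V$ for the two controls of an edge with a moving end;
- $-4V$ for both controls of an edge between resting modes.

A *$(j,L)$-word* is a word of length at most $L$ in the modes and controls of the stages $i$ with $|i-j|\le L$.

**Lemma 3.** *The variables can be chosen so that, for every $L$ and all large $j$, every nonresonant $(j,L)$-word satisfies*

$$|D_\gamma|\ge j^{-C_L}\tau_j^{-2}.$$

*Moreover, distinct main modes of these stages have horizontal wave vectors that are neither equal nor opposite.*

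*Proof.* Choose the variables independently and uniformly in their ranges, for every $j$ and every possible value of $n_j$.

Consider a nonzero homogeneous integer polynomial of degree $m$, whose variables range over intervals of at least $R$ integers. For $\eta\ge1/R$, its modulus is at least $(\eta R)^m$ outside an event of probability $C_m\eta$. To see this, factor it in one variable and apply induction to the leading coefficient.

We have $R\ge c_L2^jj^{-4}$, and we take $\eta=j^{-3}$. Apply the bound to the degree $1$ part of $D_\gamma$, to the numerator of its degree $2$ part, and to sums and differences of horizontal labels. By (2), there are $O_L(j)$ such polynomials, counting all admissible sequences. The Borel–Cantelli lemma gives a choice that works for every $L$ and all large $j$.

The degree $0$ part of $D_\gamma$ is a multiple of $N_{j-L}^2$. The degree $1$ part is a multiple of $N_{j-L}$, of size at most $j^CN_{j-L}\tau_j^{-1}$. The degree $2$ part has size at most $j^C\tau_j^{-2}$. Hence the first part that is not identically zero dominates the later ones, and it satisfies the stated bound. ∎

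## 4. Expansions

Define the wedges

$$\Omega_j=\{(t,y):-1\le t\le0,\ \ y_j+v_j|t|\le y<y_{j+1}+v_{j+1}|t|\},$$

and put $r=|t|+\tau_j$ on $\Omega_j$. Since $v_{j+1}/v_j\to2$ and $\ell_{j+1}/\ell_j\to1$, the region

$$C^{-1}v_j|t|-C\ell_j\le y-y_j\le Cv_j|t|+C\ell_j \tag{3}$$

meets only wedges $\Omega_i$ with $|i-j|\le C'$.

Let $\psi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\psi_j=\psi\big((y-y_j-v_j|t|)/\ell_j\big)$.

An *expansion* is a sum

$$w=\sum_\gamma w_\gamma(t,y)\,e^{i(\xi_\gamma\cdot x-\omega_\gamma t)}$$

with smooth envelopes $w_\gamma$, such that for some $L$ the following hold on each $\Omega_j$:

- only $(j,L)$-words occur;
- envelopes with $k_\gamma\neq0$ vanish for $|t|>L\tau_j$.

We identify expansions that agree on $\Omega_j$ for all large $j$. We write $w_\gamma=O_q$ if, for all $m$ and $l$,

$$|\partial_t^m\partial_y^lw_\gamma|\le Cj^C\tau_j^{-m}\varepsilon_jr^q\quad\text{on }\Omega_j,\qquad C=C(m,l).$$

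By Lemma 2, an expansion splits into control-type, main, zero and nonresonant parts, written $w^c,w^m,w^0,w^n$. Define classes $X^p$ of unknowns and $Y^p$ of errors as follows.

| | control type | main or zero | nonresonant |
|---|---|---|---|
| $w\in X^p$ | $O_p$ | $O_{p+1/2}$ | $D_\gamma w_\gamma=O_{p-1}$ |
| $R\in Y^p$ | $O_{p-1}$ | $O_{p-1/2}$ | $O_{p-1}$ |

By Lemma 3, nonresonant envelopes in $X^p$ are $\tau_j^2O_{p-1}$, hence $O_{p+1}$.

When applying $\mathcal E$ to expansions, we replace $A$ and $G$ by Taylor polynomials. Terms of degree at least $p+3$ are $O_p$, so the degree of truncation is immaterial once it is large.

On envelopes, $\partial_t-i\Delta$ acts as $iD_\gamma+\mathcal T_\gamma-i\partial_y^2$, where $\mathcal T_\gamma=\partial_t+2\kappa_\gamma\partial_y$. The leading part of $(u-\bar u)\Delta v$ is

$$Q(u,v)_\gamma=-\sum_{\gamma_1+\gamma_2=\gamma}(u_{\gamma_1}-\overline{u_{-\gamma_1}})\,|k_{\gamma_2}|^2v_{\gamma_2}.$$

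The *principal system* is

$$\begin{aligned}
\mathcal T_\gamma w_\gamma&=0&&(\gamma\text{ of control type}),\\
iD_\gamma w_\gamma-Q(w^c,w^m)_\gamma&=0&&(\gamma\text{ nonresonant}),\\
\mathcal T_\gamma w_\gamma-Q(w^c,w^n)_\gamma-Q(w^m+w^0,w^m)_\gamma&=0&&(\gamma\text{ main}),\\
\partial_tw_0-\textstyle\sum_{\alpha\text{ main}}|k_\alpha|^2|w_\alpha|^2&=0.
\end{aligned}\tag{4}$$

**Lemma 4.** *Let $w^{(0)}\in X^0$ solve (4), and let $\mathcal L$ be the linearization of (4) at $w^{(0)}$. Then $\mathcal E(w^{(0)})\in Y^{1/2}$. If $w-w^{(0)}\in X^{1/2}$ and $v\in X^p$ with $p\ge\frac12$, then*

$$\mathcal E(w+v)-\mathcal E(w)-\mathcal Lv\in Y^{p+1/2}.$$

*Proof.* Every $O_p$ term lies in $Y^{p+1/2}$. This covers $\partial_y^2v_\gamma$, the linear part of $G$, and $\mathcal T_\gamma v_\gamma$ for nonresonant $\gamma$.

Since $N_j\ge\tau_j^{-20}$, it also covers all terms of degree at least three, and all quadratic terms whose coefficient is at most $j^CN_j\tau_j^{-1}$. So in quadratic terms we may replace each gradient by $i$ times the carrier.

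The remaining terms have a factor with nonzero carrier. They are therefore supported where $r\asymp\tau_j$. There, $N_j^2O_qO_{q'}=O_{q+q'-3/2}$. For factors from $X^p$ and $X^{p'}$, this leaves three possibilities.

- Control type times main is $O_{p+p'-1}$. It is nonresonant by Lemma 2(a).
- Control type times nonresonant, main times main, and zero times main are $O_{p+p'-1/2}$. Only their main and zero components can fail to lie in $Y^{p+p'+1/2}$.
- All other products are $O_{p+p'}$.

Thus every product lies in $Y^{p+p'}$. Modulo $Y^{p+p'+1/2}$, only the products retained in (4) remain. The term $\nabla w\cdot\nabla w$ contributes nothing to them, because the inputs of a triad are orthogonal.

The same count with $p=p'=0$ proves the first assertion. ∎

**Lemma 5.** *Let $q>0$, and let $R$ be an expansion with only control-type and zero components, all of them $O_{q-1}$. Solving $\mathcal T_\gamma w_\gamma=R_\gamma$ backward from zero data at $t=0$ gives an expansion with $w_\gamma=O_q$.*

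*Proof.* A control-type word occurring in $\Omega_j$ has negative velocity comparable to $v_j$. Backward characteristics from the support of its source therefore stay in a region (3). Integrate along them.

For the zero word, the segment from $(t,y)\in\Omega_j$ to $(0,y)$ meets only wedges $\Omega_i$ with $i\ge j$. The integral is at most $C\sum_{i\ge j}i^C\varepsilon_ir^q\le Cj^C\varepsilon_jr^q$.

Derivatives in $y$ commute with the equation. Derivatives in $t$ are read off from it. ∎

## 5. The cascade in the principal system

**Proposition 6.** *System (4) has a solution $w^{(0)}\in X^0$ such that, for large $j$:*

- *the main modes of stage $j$ vanish for $t<-2\tau_j$, and satisfy $|k_\alpha|^2|w_\alpha|\le C^{n_j}/\tau_j$;*
- *the modes $S$ of stage $j$ satisfy $|k_S|^2|w_S|\ge1/\tau_j$ for $|y-y_j|\le\ell_j$ and $-\tau_j\le t\le0$.*

The proof occupies this section.

### 5.1 The effective equations

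Among the control-type envelopes, only those of the controls themselves will be nonzero. They are compactly supported profiles in uniform motion. We take $w_0$ real, so it does not affect the other equations.

Use the stage variables

$$s=t/\tau_j,\qquad Y=(y-y_j)/\ell_j,\qquad z_\alpha=\tau_j|k_\alpha|^2w_\alpha,\qquad u_\gamma=2\kappa_\gamma/v_j.$$

A control $c$ and a main mode $\alpha$ contribute $-|k_\alpha|^2w_cw_\alpha/(iD_{\alpha+c})$ to $w_{\alpha+c}$, and $|k_\alpha|^2\bar w_cw_\alpha/(iD_{\alpha-c})$ to $w_{\alpha-c}$. Substituting these into (4) and using Lemma 2(b,c), we get

$$(\partial_s+u_\alpha\partial_Y)z_\alpha=i\Sigma_\alpha z_\alpha+\text{edge terms}+\text{triad terms}. \tag{5}$$

The three contributions are as follows.

- The potential $\Sigma_\alpha=\tau_j|k_\alpha|^4\sum_c(D_{\alpha+c}^{-1}+D_{\alpha-c}^{-1})|w_c|^2$ is real.
- A triad with inputs $1,2$ and output $3$ contributes $z_3\bar z_2$, $z_3\bar z_1$ and $-4z_1z_2$ to the equations for $z_1,z_2,z_3$.
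- An edge contributes $g_ez_\alpha$ to the equation for $z_\beta$, and $-\bar g_ez_\beta$ to the equation for $z_\alpha$, where

$$g_e=i\tau_j|k_\alpha|^4\,\frac{D_{\alpha+a}+D_{\alpha-b}}{D_{\alpha+a}D_{\alpha-b}}\;w_a\bar w_b.$$

We have $D_{\alpha+a}=2\lambda_\alpha\cdot\xi_a$ and $D_{\alpha-b}=-2\Pi_e\cdot\xi_a$. Their sum is $2\xi_a\cdot\xi_b=D_{a+b}$. By Lemmas 2(a) and 3, the fraction has size $\tau_j^2$, up to moderate factors in both directions. Hence a moderate coupling $g_e$ requires only controls of size $O_0$, and these produce moderate potentials.

**Removing the potentials.** Each control is supported in a strip of the $(s,Y)$ plane. The strips of stage $j$ will cross $|Y|\le200$ completely during $-2<s<-1$. Strips of other stages then miss this box. Inside the box, the intersection of the two strips of an edge will meet no other strip.

Controls have negative velocity and main modes have nonnegative velocity. So in the box we can solve $(\partial_s+u_\alpha\partial_Y)\Theta_\alpha=\Sigma_\alpha$ by a sum of real functions of the variables $Y-u_cs$. Each summand is zero before its strip and constant after it.

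Replace $z_\alpha$ by $e^{-i\Theta_\alpha}z_\alpha$. This removes $\Sigma_\alpha$. It multiplies the triad coefficients by unimodular factors, which are constant between strips.

It also multiplies $g_e$ by a unimodular factor. On the support of $g_e$, this factor is a function of $Y-u_as$ times a function of $Y-u_bs$. Since $\Theta$ depends only on the moduli of the controls, the factor can be absorbed into their phases. We may therefore prescribe

$$g_e=\chi_a(Y-u_as)\,\chi_b(Y-u_bs),$$

with arbitrary smooth complex profiles that have moderate derivatives.

For an edge between resting modes, $u_a=u_b$. If no triad terms act, a pulse of constant phase produces the exact rotation

$$(z_\alpha,z_\beta)\mapsto(\cos\vartheta\,z_\alpha-e^{-i\varphi}\sin\vartheta\,z_\beta,\ \ e^{i\varphi}\sin\vartheta\,z_\alpha+\cos\vartheta\,z_\beta).$$

The angles $\vartheta,\varphi$ are at our disposal and do not depend on $Y$. We use pulses of duration $1/j$, separated by gaps of at least $1/j$. Their velocities differ by $O(j^{-2})$, so they do not cross in the box.

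### 5.2 One stage

Write $n=n_j$ and $\Lambda=\sqrt2\tanh2>1.36$. Suppose that at $s=-2$ the four received modes are supported in $|Y|\le80$ and satisfy

$$\|z-100\|_{C^0[-1,1]}\le(2C_1)^{-n}, \tag{6}$$

where $C_1$ is the absolute constant found below. All other main modes of the stage start at zero. We reproduce (6) at stage $j+1$.

**Step 1: amplification.** If a triad starts with two inputs of equal modulus $b$ and zero output, its output has modulus $2b\tanh(2bs)$ after time $s$.

For $m=0,\dots,n-1$, use a burst of eight pulses to divide each of the four current waves equally between its two triad inputs. Then wait for a time $\sqrt2/(100\Lambda^m)$.

With instantaneous bursts and received modes exactly equal to $100$, each generation would multiply the modulus by $\Lambda$. The total waiting time is less than $1/10$. A final burst moves the last outputs to the modes $S$.

All these operations are pointwise in $Y$. After rescaling amplitude and time, each generation is a smooth ODE on a bounded time interval. So it multiplies relative errors by at most an absolute constant $C_1$. The finite length of a burst adds an error $O(C^n/j)$. Once a triad has been unloaded, it no longer affects later generations.

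Hence, on $[-1,1]$,

$$z_S=\zeta\big(1+O(2^{-n}+C^n/j)\big),\qquad|\zeta|=100\Lambda^n, \tag{7}$$

with a constant $\zeta$ for each of the four carriers.

**Step 2: a transport channel.** Consider $T-Z-T'$, and denote the envelopes by the same letters. Shift and rescale time to a variable $\sigma$ in which $Z$ has velocity $1$. Then

$$\partial_\sigma T=-\bar g_1Z,\qquad(\partial_\sigma+\partial_Y)Z=g_1T-\bar g_2T',\qquad\partial_\sigma T'=g_2Z.$$

Put $Y'=Y-100$ and $\sigma'=\sigma-100$. Up to $O(j^{-2})$ errors in the slopes $3$ and $4$, take

$$g_1=c_0\,\chi_1(Y+3\sigma)\chi_1(Y+4\sigma),\qquad g_2=\eta\,\chi_2(Y'+3\sigma')\chi_2(Y'+4\sigma').$$

Here $\chi_1\ge0$ is a nonzero bump supported in $[-0.1,0.1]$. The bump $\chi_2$ is supported in $[-10,10]$ and equals $1$ on $[-9.5,9.5]$.

The first coupling reads $T$ only on $[-1,1]$. It emits a wave $Z=Z^*(Y-\sigma)$, with $Z^*$ supported in $[-1,1]$. Put $\mathcal I(T)=\int Z^*$. Fix $c_0$ small enough that $\mathcal I(1)\ne0$.

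The second coupling acts later. It equals $\eta$ wherever $|Y'|\le1$ and $|Y-\sigma|\le1$. Let $\mathcal K(\eta)T$ be the final value of $T'$, which is supported in $|Y'|\le71$.

The Duhamel series shows that $\mathcal K(\eta)$ is a convergent power series in real $\eta$, as an operator on $C^0$. On $|Y'|\le1$,

$$\mathcal K(\eta)T=\eta\,\mathcal I(T)+O(\eta^2)\|T\|_{C^0}.$$

The leading term is constant in $Y'$. The slope errors change $\mathcal K$ by $O(j^{-2})$.

The channel also gains a derivative:

$$\|\mathcal K(\eta)T\|_{C^{k+1}}\le C_k\|T\|_{C^k[-1,1]},\qquad|\eta|\le1. \tag{8}$$

To see this, differentiate $T'=\int g_2Z\,d\sigma$, substitute $\partial_YZ=-\partial_\sigma Z+g_1T-\bar g_2T'$, and integrate by parts in $\sigma$.

**Step 3: restoring the profile.** Choose $c_1,\dots,c_P$ with $\sum_\nu c_\nu\nu^k=\delta_{k1}$ for $1\le k\le P$. Put $\eta=\Lambda^{-n/2}$.

Using rotations, set $T_0=z_S/2$ and $T_\nu=\mu c_\nu z_S$ for $1\le\nu\le P$, where $\mu\in\mathbb C$ is small. This leaves at least half of the modulus in $S$.

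Run the channels one after another, channel $\nu$ with strength $\nu\eta$. In channel $0$, the second edge has $\chi_a=0$ but keeps $\chi_b=\chi_2$. This idle channel will be used in §6.

Finally, use rotations to form $O=(P+1)^{-1/2}\sum_\nu T'_\nu$. On $|Y'|\le1$,

$$O=\frac{\mu\eta}{\sqrt{P+1}}\Big(\mathcal I(z_S)+O(\eta^P+j^{-2}\eta^{-1})\|z_S\|_{C^0[-1,1]}\Big).$$

By (7), $|\mathcal I(z_S)|\asymp\|z_S\|_{C^0[-1,1]}\asymp\Lambda^n$. Choose $\mu=O(\Lambda^{-n/2})$ so that the leading term equals $200$, which is $100$ in the units of the next stage. A common phase in the last rotations cancels the final constant $e^{i\Theta_O}$.

Now fix $P$ with $\Lambda^{P/2}\ge4C_1$. Each channel occupies the box for a time $O(1/V)$, so we may fix $V$ large enough that all operations fit in $-2<s<-1$.

For large $n_*$ and large $j$, the error in $O$ is less than $(2C_1)^{-n-8}$. This is (6) for stage $j+1$. We start the induction at a large index, with a bump equal to $100$ on $[-1,1]$.

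### 5.3 Bounds up to $t=0$

Triads, real potentials and edges between resting modes conserve $\sum|z_\alpha|^2/|k_\alpha|^2$ pointwise. The transport couplings have bounded time integrals. Hence the modes of stage $j$ exist up to $s=0$, satisfy $|z_\alpha|\le C^{n_j}$, and stay in a bounded range of $Y$. After the stage ends, $|z_S|$ is constant in time.

Differentiate (5). The potentials are real and have moderate derivatives, and the Gronwall factor is at most $\exp(C^{n_j})$. So moderate $C^k$ bounds on the received modes give moderate $C^k$ bounds throughout the stage. By (8), they give moderate $C^{k+1}$ bounds on the modes passed on. Induction on $k$ shows that all derivatives are moderate.

Define $w^n$ by (4), and $w_0$ by Lemma 5. This proves Proposition 6. ∎

## 6. Corrections to all orders

Each stage amplifies perturbations. The idle channel prevents them from accumulating.

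**Proposition 7.** *For $p\ge\frac12$ and $R\in Y^p$, there is $v\in X^p$ with $\mathcal Lv=R$.*

*Proof.* Multiply $R$ by $\psi_{j_0}$, with $j_0$ large.

First solve for the control-type components and for $\operatorname{Im}v_0$, using Lemma 5. Their equations involve no other unknowns, because the sum in the last line of (4) is real.

Next eliminate the nonresonant components algebraically. What remains for the main modes is the linearization of (5), with known sources. In stage variables these sources are $O(j^C\tau_j^p)$ in every $C^k$, and are supported in bounded sets. We solve forward from zero. We are still free to add solutions of the homogeneous transport equations to the controls.

Let $\mathbf x_j$ be the correction to the four received modes at $s=-2$, restricted to $[-1,1]$. The resting dynamics is pointwise, and the channels read only $[-1,1]$. So without any addition to the controls,

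$$\mathbf x_{j+1}=\mathcal M_j\mathbf x_j+\mathbf h_j,\qquad\|\mathbf h_j\|_{C^k}\le C_kj^{C_k}\tau_j^p.$$

By Gronwall's inequality and (8),

$$\|\mathcal M_j\mathbf x\|_{C^1}\le e^{C^{n_j}}\|\mathbf x\|_{C^0},\qquad\|\mathcal M_j\mathbf x\|_{C^{k+1}}\le C_kj^{C_k}\|\mathbf x\|_{C^k}. \tag{9}$$

Now vary the vanishing profile $\chi_a$ of the idle channel by $\chi_2\pi$, where $\pi$ is a polynomial. The potentials do not change to first order, because the unperturbed profile is zero. On $|Y'|\le1$, the variation of $T'_0$ is exactly

$$\int\pi\big((1+u)Y'-u\zeta\big)Z^*(\zeta)\,d\zeta,\qquad u=3+O(j^{-2}).$$

On polynomials of degree at most $d$, this map is triangular, with diagonal entries $(1+u)^k\int Z^*$. By (7), $|\int Z^*|\ge c\|Z^*\|_\infty\ge c$. The inverse therefore has norm at most $e^{Cd^2}$.

Take $d=\lfloor\sqrt{\log j}\rfloor$. We can then add any polynomial of degree $d$ to each component of $\mathbf x_{j+1}$, at moderate cost in the control.

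By Jackson's theorem, a $C^1$ function $f$ on $[-1,1]$ lies within $C\|f\|_{C^1}/d$ of such a polynomial. Use this to cancel $\mathcal M_j\mathbf x_j$. By (2) and (9),

$$\|\mathbf x_{j+1}\|_{C^0}\le o(1)\,\|\mathbf x_j\|_{C^0}+Cj^C\tau_j^p.$$

For $j_0$ large, the factor $o(1)$ is less than $2^{-p-1}$. Hence $\|\mathbf x_j\|_{C^0}\le Cj^C\tau_j^p$, and the added controls are $O_p$.

The second bound in (9) and induction on $k$ give the same estimate in every $C^k$. The linear equations within each stage then show that all main components are $O_{p+1/2}$, with the required supports.

Finally, recover the nonresonant components algebraically, and obtain $\operatorname{Re}v_0$ from Lemma 5. ∎

Lemma 4 and Proposition 7 give, by induction, expansions $w^{(p)}\in X^p$ for $p=0,\frac12,1,\dots$ such that

$$\mathcal E\Big(\sum_{q\le p}w^{(q)}\Big)\in Y^{p+1/2}. \tag{10}$$

## 7. The exact solution

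### 7.1 Summation

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put

$$W=\sum_p\Psi_{j(p)}w^{(p)},\qquad\Psi_J=\sum_{j\ge J}(\psi_j-\psi_{j+1})\,\chi(e^{\sqrt j}t),$$

where $j(p)$ increases rapidly. The sum is finite on each wedge, and $W(t)$ has compact support for each $t<0$.

On the support of $W$ in $\Omega_j$ we have $r\le4e^{-\sqrt j}$. So every moderate factor is eventually smaller than $r^{-1/100}$. Choose $j(p)$ so that, for $j\ge j(p)$, this applies to all expansions and derivatives of order at most $p$, and so that their constants $L$ are at most $j/2$.

Then there is a sequence $p_j\to\infty$ such that, on $\Omega_j$ for large $j$,

$$|\mathcal E(W)|\le\tau_jr^{p_j}, \tag{11}$$

$$|\partial^mW|\le N_{2j}^{3|m|},\qquad|\partial^m\mathcal E(W)|\le N_{2j}^{3|m|}r^{p_j}\qquad(y<0,\ |m|\le p_j). \tag{12}$$

Here $\partial^m$ is any space-time derivative.

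For $|t|\le e^{-\sqrt j}$, these bounds follow from (10) and Taylor's formula. A partly cut-off last summand costs only a fixed power of $\tau_j^{-1}$, which $\varepsilon_j$ absorbs.

For $|t|\ge e^{-\sqrt j}$, we have $y>0$ and only zero carriers occur. Then $|\mathcal E(W)|\le\varepsilon_j\tau_j^{-3}\le\tau_jr^{\sqrt j/2}$.

On each fixed wedge, all derivatives are bounded, uniformly in the admissible sequence.

### 7.2 Making the error flat at $t=0$

On $\Omega_j\cap\{y\ge0\}$ we have $|t|\ge\tau_j$. The time slices of $\Omega_j$ have length $O(2^j)$. So (11) shows that the $L^2$ norm of $\mathcal E(W)$ on $\{y\geq0\}$ is $O(|t|^M)$ for every $M$.

On $\Omega_j\cap\{y<0\}$ we have $r\le Cj\tau_j$. Lower the ceiling so that $\bar n_{2j}=o(p_j)$, and put $\bar N_j=2^{j\bar n_{2j}}\ge N_{2j}$. By (12), each derivative of $W$ is $O(\bar N_j^C)$ there. Each derivative of $\mathcal E(W)$ is $O(\bar N_j^{-M})$ for every $M$.

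For $y<0$, solve $\mathcal E(W+e)=0$ as a formal power series in $t$, with $e(0)=0$. Each coefficient is a finite sum of terms, and each term contains a derivative of $\mathcal E(W)$ at $t=0$.

Hence each coefficient, with all its derivatives, is $O(\bar N_j^{-M})$ on $y_j\le y\le y_{j+1}$, for every $M$. In particular it extends smoothly by zero to $y\ge0$.

Borel's construction gives a smooth function $e$, compactly supported in $y$, with this Taylor series and the same decay. The bounds on the coefficients are uniform in the admissible sequence, so the same Borel cutoffs serve for every sequence.

A point with $y<y_{j+1}$ lies in no wedge of index greater than $j$. The decay of $e$ therefore absorbs the growth of $W$, and every derivative of $\mathcal E(W+e)$ is bounded on $\{y<0\}$. All these derivatives vanish at $t=0$. Thus $U=W+e$ satisfies, for small $|t|$,

$$\|\mathcal E(U)(t)\|_{L^2}\le C_M|t|^M\quad\text{for every }M, \tag{13}$$

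with $C_M$ independent of the admissible sequence.

We also need the size of $U$. Apart from $e$, which is $O(|t|)$ in every $H^k$, it consists of three parts.

- **The leading main modes.** These are bounded in Proposition 6.
- **The other terms with nonzero carrier.** These are $O_1$. On $\Omega_j$ they are supported in $|t|\le j\tau_j$, and their second spatial derivatives are $O(\tau_j^{-3/4})$.
- **The terms with zero carrier.** Wedge $j$ contributes at most $C_k\varepsilon_j\tau_j^{-k-2}$ to their $H^k$ and $C^k$ norms.

Put $t_J=-2^{-J}$. For $t\le t_{J+1}$, nonzero carriers occur only in wedges with $j\le2J$. Therefore

$$\mathcal N(U(t))\le C^{n_{4J}}/|t|\qquad(t\le t_{J+1}). \tag{14}$$

For $s<2$, wedge $j$ contributes at most $C\tau_j^{-2}N_j^{s-2}+C\tau_j$ to $\|W\|_{H^s\cap C^s}$. Since $n_*(2-s_0)\ge8$, we can make $\sup_t\|W\|_{H^{s_0}\cap C^{s_0}}$ arbitrarily small by taking $j(0)$ large.

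### 7.3 Solving backward

We now choose the admissible sequence. Put $H_J=\exp(JC_*^{n_{4J}})$, with $C_*$ a large constant.

By (13), there is a sequence $M_J\to\infty$, independent of $(n_j)$, such that $\|\mathcal E(U)\|_2\le2^{-JM_J}$ on $[t_J,0)$. Choose an admissible sequence with $n_j\to\infty$ so slowly that $C_*^{n_{4J}}=o(M_J)$. Then

$$\sup_{t_J\le t<0}\|\mathcal E(U)\|_2=O(H_J^{-M})\quad\text{for every }M. \tag{15}$$

Since $n_j\to\infty$, the numbers $\varepsilon_j$ decay faster than any power of $\tau_j$. So the zero-carrier part of $U$ is bounded in every $H^k$, and $U$ is bounded in $H^s\cap C^s$ for every $s<2$. For $t\le t_{J+1}$, the list above and (14) give

$$\|U(t)\|_{H^k}\le C_kH_J^{C_k},\qquad\int_t^{t_{J+1}}\mathcal N(U)\le\log H_J. \tag{16}$$

Let $w^J$ be the exact solution of (1) with $w^J(t_J)=U(t_J)$. Let $\tilde w^J$ equal $w^J$ before $t_J$ and $U$ after $t_J$.

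We claim that, for $J_0$ large and all $J\ge J_0$, the solution $w^{J+1}$ exists on $[t_{J_0},t_{J+1}]$ and satisfies

$$\|w^{J+1}-\tilde w^J\|_{H^4}\le H_J^{-1}. \tag{17}$$

We argue by induction on $J$, and by continuity backward from $t_{J+1}$.

As long as (17) holds, both functions lie within $\sum_{I\ge J_0}H_I^{-1}$ of $U$ in $H^4\subset W^{2,\infty}$. By Lemma 1 and (16), their $H^{2k}$ norms are at most $C_kH_J^{C_k}$. By Lemma 1 and (15), their $L^2$ distance is $O(H_J^{-M})$ for every $M$. Interpolation gives

$$\|w^{J+1}-\tilde w^J\|_{H^k}=O(H_J^{-M})\quad\text{for all }k\text{ and }M.$$

For $J_0$ large this improves (17), which proves the claim.

These differences are summable in every $H^k$. So $w^J$ converges to a solution $w\in C^\infty([t_{J_0},0);H^\infty)$ of (1), and

$$\|w(t)-U(t)\|_{H^k}\to0\quad\text{as }t\uparrow0,\ \text{for every }k. \tag{18}$$

### 7.4 End of the proof

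Shift $t_{J_0}$ to time $0$. The potential $\theta$ is a nonzero multiple of $\operatorname{Re}w$, and $\rho$ is a smooth invertible function of $\operatorname{Im}w$. Assertion 1 follows from the bounds on $U$, (17) and (18), once $j(0)$ and then $J_0$ are large.

For assertion 2, return to the unshifted time. Take $-\tau_j\le t\le-\tau_{j+1}$ and $|y-y_j|\le\ell_j$. Consider the horizontal Fourier coefficients of $\Delta_{x'}\operatorname{Re}w$ and $\Delta_{x'}\operatorname{Im}w$ at the wave vector of a mode $S$ of stage $j$.

By Proposition 6, this mode contributes at least $1/(2\tau_j)$ in modulus to each coefficient. By Lemma 3, no other leading main mode contributes. All remaining terms contribute $O(\tau_j^{-3/4})$, by §7.2 and (18).

Both coefficients are therefore at least $c/|t|$ in modulus, on a $y$-interval of length $2j^{-2}\asymp|\log|t||^{-2}$. Since $\nabla w$ is bounded in $L^2\cap L^\infty$, the chain rule transfers the resulting $L^\infty$ and $L^2$ bounds to $\nabla^2\rho$. This proves the Theorem. ∎

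## References

[A] C. Audiard, *On the time of existence of solutions of the Euler–Korteweg system*, Ann. Fac. Sci. Toulouse Math. 30 (2021).

[AH] C. Audiard, B. Haspot, *Global well-posedness of the Euler–Korteweg system for small irrotational data*, Comm. Math. Phys. 351 (2017).

[BDD] S. Benzoni-Gavage, R. Danchin, S. Descombes, *On the well-posedness for the Euler–Korteweg model in several space dimensions*, Indiana Univ. Math. J. 56 (2007).

[BMM] M. Berti, A. Maspero, F. Murgante, *Local well posedness of the Euler–Korteweg equations on $\mathbb T^d$*, J. Dynam. Differential Equations 33 (2021).

[CGIS] Y. Cacchiò, F. Giuliani, F. Iandoli, R. Scandone, *Long time strong Sobolev instability for quasilinear NLS*, arXiv:2609.37593.

[Ch] X. Chen, *Infinite cascades for the defocusing cubic nonlinear Schrödinger equation on the square torus*, arXiv:2611.24906.

[CJS] M. Colin, L. Jeanjean, M. Squassina, *Stability and instability results for standing waves of quasi-linear Schrödinger equations*, Nonlinearity 23 (2010).

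[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).

[CM] D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, arXiv:2309.08495.

[GS] F. Giuliani, R. Scandone, *Energy cascade and Sobolev norms inflation for the quantum Euler equations on tori*, arXiv:2410.21080.

[JMR] J.-L. Joly, G. Métivier, J. Rauch, *Coherent and focusing multidimensional nonlinear geometric optics*, Ann. Sci. École Norm. Sup. 28 (1995).

[KP] N. Katz, N. Pavlović, *Finite time blow-up for a dyadic model of the Euler equations*, Trans. Amer. Math. Soc. 357 (2005).

[M] F. Merle, *Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990).

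[MRRS] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, *On blow up for the energy super critical defocusing nonlinear Schrödinger equations*, Invent. Math. 227 (2022).

[T] T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016).

[X1] *Blow-up for energy supercritical defocusing nonlinear Schrödinger equations in dimensions three, four and five*, arXiv:2609.23685.

[X2] *Formation of implosion singularities in 3D compressible Navier–Stokes–Korteweg equation*, arXiv:2608.10554.
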